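\documentclass{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\lt}{lt}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vac}{|0\rangle}
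\allowdisplaybreaks

\begin{document}
\title{Level-Rank Duality for $W$-superalgebras of Type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Isomorphisms between Argyres--Douglas theories predict that the simple $W$-algebra $\W_{-N+N/q}(\fsl(N),\lambda)$ is unchanged when the partition $\lambda$ is replaced by its complement in a rectangle of width $q$, and $N$ by the size of that complement. We prove this for all $\lambda$ and $q$, whether or not the level is admissible, and we extend it to $\fsl(m|n)$.
\end{abstract}

\section{Introduction}
Quantum Drinfeld--Sokolov reduction attaches a vertex algebra $\W^k(\g,f)$ to a simple Lie algebra $\g$, a nilpotent element $f$ and a level $k\in\C$ (\cite{FF}, \cite{KRW}). It is simple for generic $k$. At special levels its simple quotient $\W_k(\g,f)$ is smaller and much less understood, and simple quotients coming from different Lie algebras can coincide. The basic example is the level-rank duality of principal $W$-algebras,
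\[
\W_{-N+N/q}(\fsl(N),(N))\cong\W_{-N'+N'/q}(\fsl(N'),(N')),\qquad q=N+N',
\]
where a nilpotent element is labelled by its Jordan type. It was observed in \cite{ABS}, and it follows from Linshaw's work on the two-parameter $\W_\infty$-algebra \cite{L}.

Four dimensional physics predicts that this duality extends to every nilpotent element. An $\mathcal N=2$ superconformal field theory determines a vertex algebra \cite{BLL}. For the Argyres--Douglas theory $D_q(\fsl(N),\lambda)$ with $N$ and $q$ coprime, this is expected to be $\W_{-N+N/q}(\fsl(N),\lambda)$ \cite{SXY}. Xie and Yan \cite{XY} conjectured isomorphisms of $W$-algebras from coincidences among such theories. Beem, Martone, Sacchi, Singh and Stedman \cite{BMS} argued that the theory is unchanged when $\lambda$ is replaced by its complement in a rectangle of width $q$.

Several special cases have been treated. When $\lambda=(1^N)$, one side is an affine vertex algebra and the statement is about a collapsing level. Such levels were studied by Arakawa, van Ekeren and Moreau \cite{AEM} in the admissible case, and by Adamovi\'c, M\"oseneder Frajria and Papi \cite{AMP} for hooks and rectangles. Creutzig and Linshaw \cite{CL} identified the affine cosets of hook-type $W$-algebras with quotients of $\W_\infty$. For rectangles, the duality is a symmetry of the matrix-extended $\W_\infty$-algebra (\cite{EP}, \cite{GRZ}). We know of no earlier proof for general partitions. The difficulty is that the universal $W$-algebras on the two sides have different generating types, and their OPEs are not known in closed form.

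Our starting point is the work of Ueda \cite{U1}. He showed that a rectangular $W$-superalgebra is generated by its fields of weight at most two as soon as one parameter $\alpha$ is nonzero. He then used the OPEs of these few fields to map the affine super Yangian densely into its enveloping algebra. In his parametrization, the duality exchanges the two parameters of the Yangian (see Section~\ref{S6}). We apply the same principle, that a few fields of low weight control the whole algebra, to arbitrary partitions. This gives the following result.

\begin{Theorem}\label{t1}
Let $q\geq1$ and let $\lambda=(\lambda_1,\dots,\lambda_m)$ be integers with $0\leq\lambda_i\leq q$. Put
\[
\lambda^c=(q-\lambda_1,\dots,q-\lambda_m),\qquad N=\sum_i\lambda_i,\qquad N'=mq-N,
\]
and suppose that $N,N'>0$. Then there is an isomorphism of vertex operator algebras
\[
\W_{-N+N/q}(\fsl(N),\lambda)\cong\W_{-N'+N'/q}(\fsl(N'),\lambda^c).
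\]
\end{Theorem}

We do not assume that $N$ and $q$ are coprime. Theorem~\ref{Main} gives the corresponding statement for $W$-superalgebras. The analogous predictions in types $B$, $C$ and $D$ are not treated here.

The proof passes through superalgebras even when $\lambda$ is an ordinary partition. We add equally many even and odd rows of every length. The enlarged algebra is generated in weights $1$ and $3/2$, and a single quadratic relation determines all correlation functions of these generators (Theorem~\ref{Rigid}). The recursion behind this resembles the BCFW recursion \cite{BCFW}. The added rows are then removed by the Duflo--Serganova functor \cite{DS}, which was applied to vertex algebras in \cite{GS}. Since this functor is not exact, we need a freely generated algebra which maps onto both sides of the duality. We obtain one by adding $p$ columns to the diagram and taking an ultraproduct over the primes $p$. This device is borrowed from the theory of Deligne categories (\cite{D}, \cite{H}).

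Section~\ref{S2} recalls $W$-superalgebras of type $A$ and describes their generators. Section~\ref{S3} contains the OPEs that we need, and Section~\ref{S4} shows that they determine the correlation functions. The duality is proved in Section~\ref{S5}, and some consequences are given in Section~\ref{S6}. The appendix proves generation in weights $1$ and $3/2$.

\section{Generators of $W$-superalgebras of type $A$}\label{S2}
In a vertex superalgebra we write $u(z)=\sum_nu_{(n)}z^{-n-1}$ for fields, $\vac$ for the vacuum, $\partial$ for the translation operator and $|u|$ for the parity. We put
\[
u\circ v=\tfrac12\big(u_{(-1)}v+(-1)^{|u||v|}v_{(-1)}u\big).
\]
A graded vertex superalgebra is \emph{connected} if its weights lie in $\frac12\Z_{\geq0}$ and $\vac$ is a basis of its weight zero part. In that case $\langle v\rangle$ denotes the coefficient of $\vac$ in $v$. Over a field, a connected algebra has a unique simple graded quotient.

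Let $F=(F_j)_{j\geq0}$ be finite dimensional superspaces over $\Q$, almost all zero. Fix homogeneous bases and call their elements \emph{rows}. A row $a\in F_j$ has parity $|a|$ and length $\lambda_a=j$. Put
\[
w_j=\sdim F_j,\qquad m_s=\sum_{j\geq s}w_j,\qquad m=m_0,\qquad N=\sum_jjw_j.
\]
We always assume $N\neq0$. Let $V$ have a basis $v_{a,s}$ $(1\leq s\leq\lambda_a)$, where $v_{a,s}$ has parity $|a|$. We call $s$ the column of $v_{a,s}$. Let $E^{s,s'}_{ab}$ be the matrix unit sending $v_{b,s'}$ to $v_{a,s}$. It is zero if one of these vectors does not exist. We identify $\g=\fsl(V)$ with $\fgl(V)/\Q\,\mathrm{id}$ and grade it by $\deg E^{s,s'}_{ab}=s-s'$. The nilpotent element $f=\sum_{a,s}E^{s-1,s}_{aa}$ satisfies
\begin{equation}\label{adf}
[f,E^{s,s'}_{ab}]=E^{s-1,s'}_{ab}-E^{s,s'+1}_{ab}.
\end{equation}

Let $\mathfrak c$ be the span of the $E^{s,s'}_{ab}$ with $s\leq s'<\lambda_b$. By \eqref{adf}, the map $\ad f\colon\mathfrak c\to\g_{<0}$ is triangular with diagonal entries $-1$, so it is invertible over $\Z$. We have $\g_{\leq0}=\g^f\oplus\mathfrak c$. The elements
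\[
y^r_{ab}=\sum_sE^{s,s+r'}_{ab},\qquad r'=r+\max(0,\lambda_b-\lambda_a),\qquad 0\leq r<\min(\lambda_a,\lambda_b),
\]
form a basis of $\fgl(V)^f$. For larger $r$ the same formula gives $y^r_{ab}=0$. The product is
\begin{equation}\label{mult}
y^r_{ab}\,y^{u}_{cd}=\delta_{bc}\,y_{ad}^{\,r+u+(|\lambda_a-\lambda_b|+|\lambda_b-\lambda_d|-|\lambda_a-\lambda_d|)/2}.
\end{equation}
We also put
\[
\fl=\bigoplus_j\fgl(F_j),\qquad\fm=\bigoplus_{|i-j|=1}\Hom(F_i,F_j),
\]
and map both spaces to $\g^f$ by $E_{ab}\mapsto y^0_{ab}$.

We use the complex of Kac and Wakimoto (\cite{KW}; see also Section~3 of \cite{U1}), with the variable $t=k+N$ in place of the level. For $x\in\g_{\leq0}$ let $x_s$ be the diagonal block of $x$ in column $s$, and put
\[
\kappa(x,y)=\sum_s\big((t-m_s)\str(x_sy_s)+\str x_s\str y_s\big)-\frac tN\str x\str y .
\]
Let $C$ be the vertex superalgebra over $\Q[t]$ freely generated by $J^x$ $(x\in\g_{\leq0})$, of parity $|x|$, and $\psi^x$ $(x\in\g_{<0})$, of the opposite parity, with
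\[
J^x(z)J^y(w)\sim\frac{J^{[x,y]}(w)}{z-w}+\frac{\kappa(x,y)}{(z-w)^2},\qquad
\psi^x(z)J^y(w)\sim\frac{\psi^{[x,y]}(w)}{z-w},\qquad\psi^x(z)\psi^y(w)\sim0.
\]
We set $J^x=0$ on $\g_{>0}$ and $\psi^x=0$ on $\g_{\geq0}$. We write $J^{s,s'}_{ab}$ and $\psi^{s,s'}_{ab}$ when $x=E^{s,s'}_{ab}$. Let $C^0$ be the subalgebra generated by the $J^x$.

The differential of $C$ is a sum $d=d'+d''$ of two anticommuting odd derivations of square zero. On the $\psi^x$, the first vanishes and the second is the Chevalley--Eilenberg differential of $\g_{>0}$. Let $\sum_ix^i\otimes x_i$ be the component in $\g_{<0}\otimes\g_{>0}$ of the Casimir tensor of the supertrace form. Written with symmetrized products, the remaining formulas are
\[
d'J^x=\psi^{[f,x]},\qquad d''J^x=-\sum_i\psi^{x^i}\circ J^{[x_i,x]}-t_{s,s'}\,\partial\psi^x\qquad(x=E^{s,s'}_{ab}),
\]
where $t_{s,s'}=t-\frac12(m_s+m_{s'})$. If $a$ and $b$ are even, the second formula reads
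\begin{equation}\label{dd}
d''J^{s,s'}_{ab}=\sum_e\Big(\sum_{s\leq u<s'}J^{s,u}_{ae}\circ\psi^{u,s'}_{eb}-(-1)^{|e|}\sum_{s<u\leq s'}\psi^{s,u}_{ae}\circ J^{u,s'}_{eb}\Big)-t_{s,s'}\,\partial\psi^{s,s'}_{ab}.
\end{equation}

\begin{Definition}[\cite{KRW}, \cite{KW}]
We put $\W(F)=\{v\in C^0\mid dv=0\}$. Its specialization at $t=k+N\in\C$ is the $W$-superalgebra $\W^k(F)=\W^k(\fsl(V),f)$. We denote its simple graded quotient by $\W_k(F)$.
\end{Definition}

These algebras do not depend on $F_0$. We need two gradings of $C$, in both of which $\partial$ has degree one. For the \emph{height}, $J^x$ has degree $1$ and $\psi^x$ has degree $0$. For the \emph{weight}, $J^{s,s'}_{ab}$ has degree $1+s'-s+(\lambda_a-\lambda_b)/2$, and $\psi^{s,s'}_{ab}$ has degree one less. Thus $y^r_{ab}$ has weight $1+r+|\lambda_a-\lambda_b|/2$. Both $d'$ and $d''$ preserve the weight. The height is lowered by one by $d'$ and is preserved by $d''$.

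If $v\in\W(F)$ has positive weight, its component of height one is $J^y$ for some $y\in\g^f$. We call $\lt v=y$ the \emph{leading term} of $v$. Comparing heights gives
\begin{equation}\label{ltb}
\lt(u_{(0)}v)=[\lt u,\lt v].
\end{equation}
The next lemma is the structure theorem of \cite{KW}. We repeat the proof because we need to control denominators. For an integer $\Delta\geq1$ put $R_\Delta=\Z[t,\frac1{(2\Delta)!\,N}]$.

\begin{Lemma}\label{PBW}
There is an $\fl$-equivariant, weight preserving linear map $X\colon\g^f\to\W(F)$ with $\lt X(y)=y$, whose image freely generates $\W(F)$. The structure constants among the PBW monomials of weight at most $\Delta$ lie in $R_\Delta$.
\end{Lemma}
\begin{proof}
By symmetrization, identify $C$ with the supersymmetric algebra on the $\partial^iJ^x$ and $\partial^i\psi^x$. Then $d'$ and $\fl$ act by derivations of this algebra. Let $h_0$ be the odd derivation with $h_0(\partial^i\psi^{[f,x]})=\partial^iJ^x$ for $x\in\mathfrak c$ and $h_0(\partial^iJ^x)=0$. Then $d'h_0+h_0d'$ counts the number $\nu$ of factors which are not of the form $\partial^iJ^y$ with $y\in\g^f$. Put $h=h_0/\nu$ if $\nu>0$, and $h=0$ if $\nu=0$. Define
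\[
X(y)=\sum_{i\geq0}(-hd'')^iJ^y .
\]
Call the summands $X_1,X_2,\dots$. Inductively $d'd''X_i=-d''d'X_i=0$, so $d'X_{i+1}=-d''X_i$. If $y\in\g_{-r'}$, then $X_i$ has height $i$ and total $\g$-degree $i-1-r'$, so it vanishes for $i>r'+1$. Hence $dX(y)=0$. The maps $h$ and $d''$ commute with $\fl$ and preserve the weight.

The component of lowest height of any $v\in\W(F)$ is killed by $d'$. It is therefore a polynomial in the $\partial^iJ^y$ with $y\in\g^f$. Subtracting the corresponding PBW monomials in the $X(y)$ and repeating, we find that these monomials form a basis. In weight at most $\Delta$, all the elements used have height at most $2\Delta$. So, apart from $N$, we have divided only by integers which are at most $2\Delta$.
\end{proof}

In particular $\W(F)$ is connected and has no elements of weight $1/2$. An element of positive weight has leading term zero if and only if it is a sum of derivatives and of normally ordered products of elements of positive weight. Hence \emph{any set of homogeneous elements whose leading terms span $\g^f$ generates $\W(F)$}.

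The part of weight $1$ is spanned by the $J^x$ $(x\in\fl)$, and the part of weight $3/2$ by the elements $G^y=X(y)$ $(y\in\fm)$. For matrix units we write $J_{ab}$ and $G_{ab}$. These are zero if $a$ or $b$ has length $0$.

The following lemma is proved by the free field limit of \cite{CL}.

\begin{Lemma}\label{generic}
Let $R$ be a domain over $\Q[t]$ in which $t$ is transcendental over $\Q$, and let $v\in\W(F)\otimes R$.
\begin{enumerate}
\item[\textup{(1)}] If $\langle Qv\rangle=0$ for every product $Q$ of modes of $\W(F)$, then $v=0$.
\item[\textup{(2)}] If $v$ has weight $1$ and $J^x_{(1)}v=0$ for all $x\in\fl$, then $v=0$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Put $t=\tau^2$. For $x\in\g_{-r}$ put $\hat J^x=\tau^{-2r-1}J^x$ and $\hat\psi^x=\tau^{-2r+1}\psi^x$, and rescale $X(y)$ like $J^y$. In these generators the OPEs and the maps $d',d'',h$ have coefficients in $\Q[\tau^{-1}]$. In each weight, the assertion says that a matrix over $\Q[\tau^{-1}]$ has independent columns. It suffices to check this at $\tau^{-1}=0$.

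There the $\hat J^x$ with $x\in\g_0$ generate a Heisenberg superalgebra with nondegenerate form, the other generators are central, and $d''\hat J^x=-\partial\hat\psi^x$. For $y\in\g^f_{-r}$ we get $\hat X(y)=\sum_{i=0}^r\partial^i\hat J^{y_i}$, where $y_0=y$ and $[f,y_i]=y_{i-1}$. As $y$ runs over a homogeneous basis of $\g^f$, the $y_r$ form a basis of $\g_0$, because $\ad f\colon\g_{-i}\to\g_{-i-1}$ is onto for $i\geq0$. Now set the central generators to zero. A nonzero polynomial in the $\partial^i\hat X(y)$ becomes a nonzero polynomial in the Heisenberg variables. The modes of $\partial^r\hat J^{y_r}$ include nonzero multiples of all partial derivatives in these variables. A suitable product of them gives a nonzero constant.

(2) The coefficient of $t$ in $\kappa$ is the supertrace form of $\fsl(V)$, which is nondegenerate on the image of $\fl$.
\end{proof}

Next we remove pairs of rows. Let $\tilde F_j=F_j\oplus\Q^{r_j|r_j}$, and mark objects attached to $\tilde F$ by a tilde. Let $\xi\in\tilde\fl$ send the new odd rows bijectively to the new even rows and kill all other rows. Then $D=J^\xi_{(0)}$ is an odd derivation with $D^2=0$. By equivariance it kills $\tilde X(y^r_{ab})$ whenever $a$ and $b$ are rows of $F$.

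\begin{Lemma}\label{DS}
There is a graded homomorphism $\rho\colon\ker(D|\W(\tilde F))\to\W(F)$ with the following property. If $\lt v$ is a linear combination of $y^r_{ab}$ with $a,b$ rows of $F$, then $\lt\rho(v)$ is the same linear combination. In particular $\rho$ fixes $J_{ab}$ and $G_{ab}$ for such $a,b$.
\end{Lemma}
\begin{proof}
The numbers $m_s$ and $N$ are the same for $F$ and $\tilde F$. So the inclusion $\fsl(V)\subset\fsl(\tilde V)$ makes $C$ a vertex subalgebra of $\tilde C$. The matrix units involving a new row span an acyclic complement of $\fgl(V)$ for $\ad\xi$. Hence $\fsl(V)\to\fsl(\tilde V)$ is a quasi-isomorphism. By symmetrization and the K\"unneth formula, $\ker(D|\tilde C)=C\oplus D\tilde C$. The second summand is an ideal of the kernel, so the projection $\rho$ onto $C$ is a homomorphism. It preserves height and weight, which gives the assertion on leading terms.

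For $x\in\fsl(V)$, the difference $\tilde dJ^x-dJ^x$ is killed by $D$ and is quadratic in generators from the acyclic complement. So it lies in $D\tilde C$. Since $\tilde d$ anticommutes with $D$, it follows that $\rho\tilde d=d\rho$ on $\ker(D|\tilde C^0)$.
\end{proof}

When rows of all lengths in an interval are present, the fields $J$ and $G$ generate the algebra.

\begin{Theorem}\label{Gen}
Let $n\geq0$ and $q\geq1$. Suppose that $F_j$ has at least two even rows for $n\leq j\leq n+q$, and that $F_j=0$ otherwise. Put $\alpha=t-m$.
\begin{enumerate}
\item[\textup{(1)}] For all $a\neq b$ and $r\geq0$, the elements $y^r_{ab}$ and $(-1)^{|a|}y^r_{aa}-(-1)^{|b|}y^r_{bb}$ are integral combinations of iterated brackets of elements $y^0_{cd}$ of weights $1$ and $3/2$.
\item[\textup{(2)}] For distinct even rows $a,b$ of length $n$ and $1\leq r<n$, there are elements $Z^r_{ab}\in\W(F)$ of weight $r+1$ such that $\lt Z^r_{ab}=y^r_{ab}$, $(J_{aa})_{(0)}Z^r_{ab}=Z^r_{ab}$ and
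\[
\lt\big((Z^1_{ab})_{(1)}Z^r_{ba}\big)=\alpha\,(y^r_{aa}+r\,y^r_{bb}).
\]
\item[\textup{(3)}] The $J^x$ $(x\in\fl)$ and $G^y$ $(y\in\fm)$ generate $\W(F)[\alpha^{-1}]$. If $n=0$, they generate $\W(F)$.
\end{enumerate}
In weights at most $\Delta$, these assertions hold with coefficients in $R_\Delta$, or in $R_\Delta[\alpha^{-1}]$ where $\alpha$ is inverted.
\end{Theorem}
We postpone the proof to the appendix.

\section{OPEs of $W$-superalgebras}\label{S3}
We need only two facts about the fields $J$ and $G$.

\begin{Lemma}\label{level}
For $x,x'\in\fl$ and $y\in\fm$ we have
\begin{equation}\label{JJ}
J^x(z)J^{x'}(w)\sim\frac{J^{[x,x']}(w)}{z-w}+\frac{\kappa(x,x')}{(z-w)^2},\qquad
J^x(z)G^y(w)\sim\frac{G^{[x,y]}(w)}{z-w}.
\end{equation}
If $x^{(j)}$ denotes the component of $x$ in $\fgl(F_j)$, then
\begin{equation}\label{kappa}
\kappa(x,x')=\sum_{i,j}c_{ij}\Big(\str x^{(i)}\str x'^{(j)}-w_i\str(x^{(j)}x'^{(j)})\Big),\qquad c_{ij}=\min(i,j)-\frac{t\,ij}N .
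\end{equation}
\end{Lemma}
\begin{proof}
The second OPE follows from equivariance and the absence of weight $1/2$. Substitute $x_s=\sum_{j\geq s}x^{(j)}$ into the definition of $\kappa$. The coefficient of $\str x^{(i)}\str x'^{(j)}$ is $c_{ij}$. The coefficient of $\str(x^{(j)}x'^{(j)})$ is $\sum_{s=1}^j(t-m_s)=-\sum_iw_ic_{ij}$.
\end{proof}

\begin{Lemma}\label{quad}
Let $a,b,c,d$ be four distinct even rows with $|\lambda_a-\lambda_b|=|\lambda_c-\lambda_d|=1$. Then
\begin{equation}\label{GG}
G_{ab}(z)G_{cd}(w)\sim
\begin{cases}
(\lambda_a-\lambda_b)\dfrac{(J_{ad}\circ J_{cb})(w)}{z-w}&\text{if }\lambda_a=\lambda_d\text{ and }\lambda_b=\lambda_c,\\
0&\text{otherwise.}
\end{cases}
\end{equation}
\end{Lemma}
\begin{proof}
Both sides vanish if one of the rows has length $0$, so we exclude this. For $i\geq0$ the element $(G_{ab})_{(i)}G_{cd}$ has weight $2-i$, and the diagonal matrices in $\fl$ act on it by $\epsilon_a-\epsilon_b+\epsilon_c-\epsilon_d$. A PBW monomial with this eigenvalue has at least two factors. If its weight is at most $2$, it must be $J_{ad}\circ J_{cb}$. Thus only one coefficient has to be computed. By skew-symmetry we may assume that $\lambda_a=\lambda_d=j+1$ and $\lambda_b=\lambda_c=j$.

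Then $G_{ab}=\sum_{s\leq j}J^{s,s}_{ab}$. We claim that
\begin{align*}
G_{cd}=\sum_{s\leq j}J^{s,s+1}_{cd}
&-\sum_{\lambda_e>j}(-1)^{|e|}\sum_{s<s'}J^{s,s}_{ce}\circ J^{s',s'}_{ed}
+\sum_{\lambda_e\leq j}(-1)^{|e|}\sum_{s\geq s'}J^{s,s}_{ce}\circ J^{s',s'}_{ed}\\
&-\sum_{s\leq u\leq j}t_{u,u+1}\,\partial J^{s,s}_{cd}
\end{align*}
(compare \cite{U2}). Apply $d'$ to the last three sums. By \eqref{adf} the results telescope. They cancel, in this order, the terms of $d''\sum_sJ^{s,s+1}_{cd}$ in \eqref{dd} with $\lambda_e>j$, those with $\lambda_e\leq j$, and those containing $\partial\psi$. The last three sums are killed by $d''$. So the right hand side lies in $\W(F)$. It has weight $3/2$ and leading term $y^0_{cd}$, which proves the claim.

The derivation $(G_{ab})_{(0)}$ sends $J^{s,s}_{ca}$ to $-J^{s,s}_{cb}$ and $J^{s,s}_{bd}$ to $J^{s,s}_{ad}$. It kills all other generators occurring in $G_{cd}$. Hence
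\[
(G_{ab})_{(0)}G_{cd}=\sum_{s<s'}J^{s,s}_{cb}\circ J^{s',s'}_{ad}+\sum_{s\geq s'}J^{s,s}_{cb}\circ J^{s',s'}_{ad}=J_{cb}\circ J_{ad}.\qedhere
\]
\end{proof}

\section{Rigidity of correlation functions}\label{S4}
In this section we fix $F=(F_0,\dots,F_q)$, a domain $R\supset\Q$, and an $R$-valued form $\kappa$ on $\fl$ of the shape \eqref{kappa}, with an arbitrary symmetric matrix $(c_{ij})$.

\begin{Definition}
A \emph{chain of level $\kappa$} is a connected vertex superalgebra $U$ over $R$ with $U_{1/2}=0$, together with even linear maps $\fl\to U_1$, $x\mapsto J^x$, and $\fm\to U_{3/2}$, $y\mapsto G^y$. We require that the $J^x$ span $U_1$ and that \eqref{JJ} and \eqref{GG} hold.
\end{Definition}

A \emph{word} $P$ is a formal product of symbols $J^x_{(i)}$ and $G^y_{(i)}$. For a chain $U$ we put $\langle P\rangle_U=\big\langle P\vac\big\rangle\in R$. The definition of a chain says nothing about the OPE of $G_{ab}$ and $G_{cd}$ when two indices coincide. Nevertheless we have the following.

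\begin{Theorem}\label{Rigid}
Let $U$ and $U'$ be chains of level $\kappa$. Suppose that no nonzero element of $U'_1$ is killed by all $J^x_{(1)}$. Let $s\geq2$, and suppose that every $F_j$ has at least $s$ even rows. Then $\langle P\rangle_U=\langle P\rangle_{U'}$ for every word $P$ containing at most $s$ symbols $G$.
\end{Theorem}
\begin{proof}
We use the first fundamental theorem for general linear Lie superalgebras (\cite{BR}, \cite{S}): an $\fl$-invariant multilinear form on $\fm^{\otimes i}$ is a linear combination of complete contractions of indices. For $i\leq s$, the coefficient of a contraction is, up to sign, the value of the form on a tuple $(E_{a_1b_1},\dots,E_{a_ib_i})$ in which $a_1,\dots,a_i$ are distinct even rows and $b_1,\dots,b_i$ is a permutation of them. We call such tuples \emph{separated}.

We first treat the poles of order at least two. Let $k_a$ be the coefficient of $\str(x^{(j)}x'^{(j)})$ in $\kappa$ for $j=\lambda_a$. Take distinct even rows with $\lambda_a=\lambda_d$ and $\lambda_b=\lambda_c=\lambda_a\pm1$. By \eqref{GG},
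\[
(G_{dc})_{(0)}G_{ba}=(\lambda_a-\lambda_b)\,J_{da}\circ J_{bc}.
\]
Applying $(J_{ad})_{(1)}(J_{cb})_{(1)}$ and using \eqref{JJ}, we get
\[
(G_{ab})_{(2)}G_{ba}=(\lambda_b-\lambda_a)\,k_ak_b\vac .
\]
By invariance, $G^y_{(2)}G^{y'}$ is the same scalar in $U$ and $U'$ for all $y,y'$. Next, choose $x'$ with $G^y_{(1)}G^{y'}=J^{x'}$ in $U$. In both chains we have
\[
J^x_{(1)}\big(G^y_{(1)}G^{y'}-J^{x'}\big)=G^{[x,y]}_{(2)}G^{y'}-\kappa(x,x')\vac .
\]
The right hand side vanishes in $U$, hence also in $U'$. So $G^y_{(1)}G^{y'}=J^{x'}$ holds in $U'$ too. The products $G^y_{(i)}G^{y'}$ with $i\geq3$ have negative weight and vanish.

We now argue by induction on the number $i\leq s$ of symbols $G$ in $P$. Using \eqref{JJ}, move the nonnegative modes of $J$ to the right and the negative modes to the left, where they give zero. This reduces us to words without $J$. By invariance it suffices to compare
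\[
\Phi=\big\langle G_{a_1b_1}(z_1)\cdots G_{a_ib_i}(z_i)\vac\big\rangle
\]
for separated tuples. The series $\Phi$ is the expansion of a rational function. Its poles in $z_1$ lie at $z_2,\dots,z_i$, and the principal parts are given by the OPEs. For $l\leq1$ and every $v$ we have $\langle G^y_{(l)}v\rangle=0$, since there are no vectors of weight $1/2$ or of negative weight. Therefore $\Phi=O(z_1^{-3})$ as $z_1\to\infty$.

Consider the difference $\Phi_U-\Phi_{U'}$. Its poles of order at least two in $z_1$ vanish, by the second paragraph of the proof and the induction hypothesis. There is exactly one $u$ with $a_u=b_1$ and exactly one $v$ with $b_v=a_1$. For $l\neq1,u,v$, the rows $a_1,b_1,a_l,b_l$ are distinct. So the residue at $z_l$ vanishes by \eqref{GG} and the induction hypothesis. Thus $\Phi_U-\Phi_{U'}$, as a function of $z_1$, has at most two poles, both simple, and is $O(z_1^{-3})$ at infinity. Such a rational function is zero.
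\end{proof}

\section{Level-rank duality}\label{S5}
From now on $F=(F_0,\dots,F_q)$ with $q\geq1$. Define $F^c$ by $F^c_j=F_{q-j}$. It has the same rows as $F$, with lengths $q-\lambda_a$. Put $N'=mq-N$.

\begin{Theorem}\label{Main}
Suppose that $N\neq0$ and $N'\neq0$. Then there is an isomorphism of graded vertex superalgebras
\[
\W_{-N+N/q}(F)\cong\W_{-N'+N'/q}(F^c)
\]
which sends $J^x$ to $J^x$ for every $x\in\fl$.
\end{Theorem}
\begin{proof}
Write $S(F)$ for the left hand side, so that the right hand side is $S(F^c)$. We first reduce to the case $F_q\neq0$. Suppose that this case is known. By symmetry, so is the case $F_0\neq0$. Let $F^-$, $F^+$ and $F^{\pm}$ be obtained by adding $\Q^{1|1}$ to $F_0$, to $F_q$, and to both. This changes neither $N$ nor $N'$. Rows of length $0$ have no effect on $S$, so
\[
S(F)=S(F^-)\cong S((F^-)^c)=S((F^\pm)^c)\cong S(F^\pm)=S(F^+)\cong S((F^+)^c)=S(F^c).
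\]
We therefore assume $F_q\neq0$. We shall construct a connected vertex superalgebra with graded surjections onto both universal $W$-superalgebras. This is enough, since its simple graded quotient is unique.

Fix a nonprincipal ultrafilter $\mathcal U$ on the set of primes and form the ultraproduct
\[
\R=\prod\nolimits_{\mathcal U}\Z_{(p)}[t,(t-m)^{-1}].
\]
It contains $\Q$. Let $n\in\R$ be the class of the sequence $(p)_p$. The elements $q+n$ and $N+mn$ are units. Consider the domains
\[
\R_1=\prod\nolimits_{\mathcal U}\mathbb F_p[t,(t-m)^{-1}],\qquad\R_2=\prod\nolimits_{\mathcal U}\Z_{(p)},\qquad K=\prod\nolimits_{\mathcal U}\mathbb F_p .
\]
We define homomorphisms between them factor by factor. The maps $\R\to\R_1$ and $\R_2\to K$ are reduction modulo $p$. The map $\R\to\R_2$ sends $t$ to $(N+mp)/(q+p)$, and $\R_1\to K$ sends $t$ to $N/q$. The last two maps are defined because they send $t-m$ to $-N'/(q+p)$ and $-N'/q$, which are units for almost all $p$. The two composites $\R\to K$ are equal. The field $K$ has characteristic zero and at most the cardinality of the continuum, so we may fix an embedding $K\subset\C$.

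Let $F[p]$ be obtained from $F$ by making every row $p$ boxes longer. For $p>\Delta$, the PBW monomials of weight at most $\Delta$ in $\W(F[p])$ are indexed by a set which does not depend on $p$. By Lemma~\ref{PBW}, their structure constants lie in $\Z_{(p)}[t]$ for almost all $p$. Each structure constant thus defines an element of $\R$. Every instance of the axioms of a vertex superalgebra involves finitely many structure constants. So we obtain a connected vertex superalgebra $\A(F)$ over $\R$. It is freely generated by elements $X(y^r_{ab})$ for \emph{all} $r\geq0$, subject only to the linear relation $\sum_aX(y^0_{aa})=0$. Leading terms are defined as before, and \eqref{mult} and \eqref{ltb} hold.

We compare $\A(F)$ with the two algebras
\[
\W_1(F)=\W(F)\otimes\R_1\quad(t\mapsto t),\qquad
\W_2(F)=\W(F^c)\otimes\R_2\quad\Big(t\mapsto\frac{N'}{q+n}\Big).
\]
In both cases the image of $t$ is transcendental over $\Q$. Below, $\lambda_a$ always means the length of $a$ in $F$. In $\W_2(F)$ we change the sign of $G_{ab}$ whenever $\lambda_a<\lambda_b$. By Lemmas~\ref{level} and \ref{quad}, the three algebras are then chains for $F$. For $\A(F)$ the level is given by
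\[
c_{ij}=n+\min(i,j)-\frac{t\,(n+i)(n+j)}{N+mn}\qquad(0\leq i,j\leq q).
\]
In $\R_1$ we have $n=0$, so this is the level of $\W_1(F)$. In $\R_2$ it becomes
\[
\frac{(n+\min(i,j))(q-\max(i,j))}{q+n}=\min(q-i,q-j)-\frac{(q-i)(q-j)}{q+n},
\]
which is the level of $\W_2(F)$.

Put $\tilde F_j=F_j\oplus\Q^{2|2}$ for $0\leq j\leq q$.

\begin{Claim}\label{C1}
For $i=1,2$ there is a graded homomorphism $\phi_i\colon\A(\tilde F)\otimes\R_i\to\W_i(\tilde F)$ which fixes all $J^x$ and $G^y$.
\end{Claim}
\begin{proof}
Let $P$ be a word for $\tilde F$ with $s$ symbols $G$. By Lemma~\ref{DS}, its value $\langle P\rangle$ does not change when $\Q^{s|s}$ is added to every $\tilde F_j$. This holds in $\W_i$ and in each $\W(\tilde F[p])$, hence also in $\A$. After this enlargement Theorem~\ref{Rigid} applies, by Lemma~\ref{generic}\,(2). So $\langle P\rangle$ is the same in $\A(\tilde F)\otimes\R_i$ and in $\W_i(\tilde F)$.

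By Theorem~\ref{Gen}\,(3), both algebras are generated by $J$ and $G$. For $\A(\tilde F)$ we use here that $t-m$ is a unit of $\R$. Suppose that a linear combination $P$ of words satisfies $P\vac=0$ in $\A(\tilde F)\otimes\R_i$. Then $\langle QP\rangle=0$ in $\W_i(\tilde F)$ for all words $Q$. Lemma~\ref{generic}\,(1) gives $P\vac=0$ in $\W_i(\tilde F)$. Thus $P\vac\mapsto P\vac$ is well defined. It intertwines the generating fields, so it is a homomorphism.
\end{proof}

Extend scalars along $\R_i\to K\subset\C$. Then $\phi_1$ and $\phi_2$ have the same source $\A(\tilde F)\otimes\C$. Their targets become $\W^{-N+N/q}(\tilde F)$ and $\W^{-N'+N'/q}(\tilde F^c)$. Let $D=J^\xi_{(0)}$ be as in Lemma~\ref{DS}, and let $\mathcal B$ be its kernel on $\A(\tilde F)\otimes\C$. This is a connected vertex superalgebra. It contains $X(y^r_{ab})$ for all rows $a,b$ of $F$. Both $\phi_i$ commute with $D$, so we obtain homomorphisms
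\[
\rho\phi_1\colon\mathcal B\to\W^{-N+N/q}(F),\qquad\rho\phi_2\colon\mathcal B\to\W^{-N'+N'/q}(F^c).
\]

\begin{Claim}\label{C2}
The homomorphisms $\rho\phi_1$ and $\rho\phi_2$ are surjective.
\end{Claim}
\begin{proof}
The map $\phi_i$ preserves derivatives and normally ordered products. So it induces a map $\bar\phi_i$ on leading terms, which is a homomorphism of Lie superalgebras by \eqref{ltb}. By \eqref{mult}, there are also homomorphisms with the same sources and targets given by
\[
\pi_1(y^r_{ab})=y^r_{ab},\qquad\pi_2(y^r_{ab})=(-1)^{r+\max(0,\lambda_b-\lambda_a)}\,y^r_{ab}.
\]
The maps $\bar\phi_i$ and $\pi_i$ agree in weights $1$ and $3/2$. Hence they agree on all the elements listed in Theorem~\ref{Gen}\,(1).

Let $i=1$. Take distinct even rows $a,b\in\tilde F_0$. Then $\phi_1(J_{aa})=0$, so
\[
\phi_1(Z^1_{ab})=\phi_1\big((J_{aa})_{(0)}Z^1_{ab}\big)=0 .
\]
Since $\alpha=-N'/q\neq0$, Theorem~\ref{Gen}\,(2) shows that $\bar\phi_1$ kills $y^r_{aa}+ry^r_{bb}$ for every $r\geq1$. So does $\pi_1$. These elements, those of Theorem~\ref{Gen}\,(1) and those of weight one span all leading terms. Therefore $\bar\phi_1=\pi_1$. By Lemma~\ref{DS}, the element $\rho\phi_1(X(y^r_{cd}))$ has leading term $y^r_{cd}$ for all rows $c,d$ of $F$. Hence $\rho\phi_1$ is surjective.

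Let $i=2$. For distinct rows $c,d$ of $F$, the element $\rho\phi_2(X(y^r_{cd}))$ has leading term $\pm y^r_{cd}$. For the diagonal terms, choose a row $e\in F_q$. It has length $0$ in $F^c$, so $\pi_2(y^r_{ee})=0$. Thus
\[
X\big((-1)^{|c|}y^r_{cc}-(-1)^{|e|}y^r_{ee}\big)\in\mathcal B
\]
is mapped to an element with leading term $\pm y^r_{cc}$. Hence $\rho\phi_2$ is surjective.
\end{proof}

By Claim~\ref{C2}, both $S(F)$ and $S(F^c)$ are the simple graded quotient of $\mathcal B$. Both surjections fix $J^x$ for $x\in\fl$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Take $F$ purely even, with rows of lengths $\lambda_1,\dots,\lambda_m$. For Lie algebras the $W$-algebra does not depend on the choice of good grading \cite{AKM}, and our weight is the conformal weight for the Dynkin grading. Theorem~\ref{Main} identifies the two sides as a graded vertex algebra $S$.

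It remains to compare the two conformal vectors $\omega$ and $\omega'$. We have $\omega_{(1)}\omega'=2\omega'$ and $\omega'_{(1)}\omega=2\omega$. By skew-symmetry, $\omega'-\omega=\partial u$ for some $u\in S_1$. The currents are primary for both conformal vectors \cite{KW}, so $u_{(1)}S_1=0$. The invariant bilinear form of the simple algebra $S$ is nondegenerate \cite{Li}. Hence $u=0$.
\end{proof}

\section{Collapsing levels and rectangular $W$-superalgebras}\label{S6}
Parts equal to $0$ may be appended to $\lambda$ at will, and they become parts equal to $q$ in $\lambda^c$. This gives a vertex algebra version of the row removal rule of Kraft and Procesi \cite{KP}.

\begin{Corollary}\label{row}
Let $\mu$ be a partition of $M\geq1$ with parts at most $q$. Let $a\geq0$ and $N=M+aq$. Then
\[
\W_{-N+N/q}(\fsl(N),(q^a,\mu))\cong\W_{-M+M/q}(\fsl(M),\mu).
\]
\end{Corollary}
\begin{proof}
Append one part $0$ to both partitions. Their complements then have the same nonzero parts and positive size. Apply Theorem~\ref{t1} twice.
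\end{proof}

\begin{Corollary}
Let $q,s\geq2$ and $a\geq0$. Let $\lambda$ be $(q^a,1^s)$ or $(q^a,(q-1)^s)$, and let $N$ be its size. Then $\W_{-N+N/q}(\fsl(N),\lambda)$ is the simple affine vertex algebra of $\fsl(s)$ at level $-s+s/q$.
\end{Corollary}
\begin{proof}
Use Corollary~\ref{row} in the first case and Theorem~\ref{t1} in the second.
\end{proof}

These are collapsing levels of the kind studied in \cite{AEM} and \cite{AMP}, obtained here for all $a$ and with no admissibility condition. In general neither side of Theorem~\ref{t1} is affine, principal, of hook type or rectangular. For instance, $q=6$ and $\lambda=(3,2)$ give
\[
\W_{-25/6}(\fsl(5),(3,2))\cong\W_{-35/6}(\fsl(7),(4,3)),
\]
with central charge $-47$.

Finally we specialize Theorem~\ref{Main} to the superalgebras of \cite{U1}, and use the letters $m,n,l$ as in that paper.

\begin{Corollary}
Let $m\neq n$ and $l,l'\geq1$. Define $k$ and $k'$ by
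\[
k+l(m-n)=\frac{l(m-n)}{l+l'},\qquad k'+l'(m-n)=\frac{l'(m-n)}{l+l'}.
\]
Then $\W_k(\fsl(ml|nl),(l^{(m|n)}))\cong\W_{k'}(\fsl(ml'|nl'),(l'^{(m|n)}))$.
\end{Corollary}
\begin{proof}
Take $q=l+l'$, $F_l=\Q^{m|n}$, and $F_j=0$ for $j\neq l$.
\end{proof}

\begin{Remark}
The Yangian parameters attached to the first algebra in \cite{U1} are $\varepsilon_1=-l'/(l+l')$ and $\varepsilon_2=-l/(l+l')$. For the second algebra the two values are interchanged.
\end{Remark}

\appendix
\section{The proof of Theorem~\ref{Gen}}
We follow the plan of the appendix of \cite{U1}. Zeroth products give all leading terms of supertrace zero, and one first product gives the remaining direction, with a coefficient proportional to $\alpha$.

\begin{proof}[Proof of \textup{(1)}]
We treat $y^r_{ab}$ with $a\neq b$ by induction on the weight. Suppose that the weight is at least $2$. Choose a row $e\neq b$ with $|\lambda_e-\lambda_a|=1$. If $\lambda_a\neq\lambda_b$, choose it so that $\lambda_e$ is closer to $\lambda_b$ than $\lambda_a$ is. By \eqref{mult},
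\[
y^r_{ab}=[y^0_{ae},y^r_{eb}]\quad\text{if }\lambda_a\neq\lambda_b,\qquad
y^r_{ab}=[y^0_{ae},y^{r-1}_{eb}]\quad\text{if }\lambda_a=\lambda_b .
\]
This proves the first assertion. The second is clear for $r=0$. For $r\geq1$ and $|\lambda_a-\lambda_b|=1$ we have
\[
[y^0_{ab},y^{r-1}_{ba}]=y^r_{aa}-(-1)^{|a|+|b|}y^r_{bb}.
\]
Any two rows are joined by a sequence of such pairs, so the second assertion follows.
\end{proof}

\begin{proof}[Proof of \textup{(2)}]
For $s,s'\leq n$ we have $t_{s,s'}=\alpha$. Put
\begin{align*}
A^r_{ab}&=\sum_sJ^{s,s+r}_{ab},\\
B^r_{ab}&=\alpha\sum_s(s-1)\,\partial J^{s,s+r-1}_{ab}
-\sum_e(-1)^{|e|}\sum_{i+i'=r-1}\ \sum_{s+i<s'}J^{s,s+i}_{ae}\circ J^{s',s'+i'}_{eb}.
\end{align*}
Only the first $n$ columns occur. By \eqref{adf},
\begin{gather*}
\sum_{s<s'-i}d'J^{s,s+i}_{ae}=-\psi^{s'-i-1,s'}_{ae},\qquad
\sum_{s'>u}d'J^{s',s'+i'}_{eb}=\psi^{u,u+i'+1}_{eb},\\
\sum_s(s-1)\,d'J^{s,s+r-1}_{ab}=\sum_s\psi^{s,s+r}_{ab}.
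\end{gather*}
Comparing with \eqref{dd}, we get $d'B^r_{ab}=-d''A^r_{ab}$. As in the proof of Lemma~\ref{PBW}, the element
\[
Z^r_{ab}=A^r_{ab}+\sum_{i\geq0}(-hd'')^iB^r_{ab}
\]
lies in $\W(F)$ and has coefficients in $R_{r+1}$. It has the required weight, leading term and eigenvalue for $(J_{aa})_{(0)}$.

A first product lowers the total height by two. So the height one component of $(Z^1_{ab})_{(1)}Z^r_{ba}$ is $(A^1_{ab})_{(1)}B^r_{ba}+(B^1_{ab})_{(1)}A^r_{ba}$. By skew-symmetry this equals
\begin{equation}\label{app}
(A^1_{ab})_{(1)}B^r_{ba}+(A^r_{ba})_{(1)}B^1_{ab}.
\end{equation}
For even $y\in\g_{<0}$ we have
\[
J^y_{(1)}\partial J^u=J^{[y,u]},\qquad J^y_{(1)}\big(J^u_{(-1)}J^v\big)=J^{[[y,u],v]}.
\]

The quadratic terms do not contribute to \eqref{app}. To see this for the first summand, let $y=y^1_{ab}$, $u=E^{s,s+i}_{be}$ and $v=E^{s',s'+i'}_{ea}$ with $s+i<s'$. Then $uv=vu=0$, so the double brackets are combinations of $uyv$ and $vyu$. The product $uyv$ could be nonzero only if $e=a$ and $e=b$. The product $vyu$ could be nonzero only if $s'+i'<s$. Both are impossible. The same argument applies to the second summand.

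The derivative terms show that \eqref{app} is $\alpha J^x$, where
\begin{align*}
x&=\sum_s(s-1)\big([y^1_{ab},E^{s,s+r-1}_{ba}]+[y^r_{ba},E^{s,s}_{ab}]\big)\\
&=\sum_s(s-1)\big(E^{s-1,s+r-1}_{aa}-E^{s,s+r}_{bb}+E^{s-r,s}_{bb}-E^{s,s+r}_{aa}\big)=y^r_{aa}+r\,y^r_{bb}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of \textup{(3)}]
Let $\W'$ be the subalgebra generated by $J$ and $G$. We argue by induction on the weight. Suppose that $\W'$ contains all elements of weight less than $\delta$, where $\delta\geq2$. Then it contains all elements of weight $\delta$ with leading term zero. By (1) and \eqref{ltb}, it contains every element of weight $\delta$ whose leading term is a combination of the elements listed in (1). This settles the case $\delta\notin\Z$.

Let $\delta=r+1$. It remains to obtain $y^r_{aa}$ as a leading term for one row $a$. Take distinct even rows $a,b$ of length $n$. If $r\geq n$, then $y^r_{aa}=0$ and there is nothing to prove. This covers the case $n=0$. If $r<n$, then $Z^1_{ab}$ and $Z^r_{ba}$ lie in $\W'$. By (2), their first product has leading term
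\[
(r+1)\alpha\,y^r_{aa}-r\alpha\,(y^r_{aa}-y^r_{bb}).
\]
Since $(r+1)\alpha$ is invertible, the induction is complete.
\end{proof}

\end{document}
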